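# Sharp Hardy–Littlewood–Sobolev inequalities on complex flag manifolds of arbitrary rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Branson proposed extending Beckner's sharp Moser–Trudinger inequality from the sphere to geometries of higher rank. We do this, in the dual logarithmic Hardy–Littlewood–Sobolev (HLS) form, for every complex semisimple group and every parabolic subgroup. On all these flag manifolds we also prove the sharp reversed HLS inequality for every exponent, and the sharp $L^p\to L^{p'}$ inequality for an interval of exponents. We determine the extremals, and in the logarithmic and reversed cases we classify all solutions of the Euler–Lagrange equations. A Bochner identity replaces both rearrangement and positivity of the kernel.

## 1. Introduction

### 1.1. Previous results

Branson's aim, quoted in [BFM], was to generalize Beckner's inequality "to a fact about CR geometry, and eventually other rank 1 and higher rank geometries". Ørsted [Ø, Appendix] conjectured that the sharp HLS inequality, read as a contraction property of normalized intertwining operators, holds for other groups and suitable real parameters. The best previous results known to me are as follows.

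- **Round spheres.** The sharp HLS inequality is due to Lieb [L], the logarithmic one to Beckner [Be] and Carlen–Loss [CL], and the reversed one to Dou–Zhu [DZ].
- **CR spheres.** The logarithmic inequality is due to Branson–Fontana–Morpurgo [BFM], and the HLS inequality to Frank–Lieb [FL].
- **Quaternionic and octonionic spheres.** Christ–Liu–Zhang [CLZ] obtained part of the range, excluding the logarithmic endpoint.
- **Projective spaces.** Convex geometry gives the inequalities for $|\langle x,y\rangle|^q$ when $q>0$ and for a discrete set of negative $q$ [LZ, APPS, EH].

Apart from projective spaces, I know of no higher rank case in which these sharp inequalities were known. A different extension of the logarithmic inequality to Fano manifolds [Bm], see also [ABS], uses the nonlinear pluricomplex energy in place of an intertwining operator.

### 1.2. Setting

Let $X=G/P$ be a complex flag manifold. We take $G$ to be the simply connected cover of $\mathrm{Aut}^0(X)$, which is semisimple [De]. This loses no generality, and it ensures that $\mathfrak g$ contains every holomorphic vector field on $X$. Let $K\subset G$ be maximal compact and put $\mathfrak p=i\mathfrak k$.

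Let $\Delta_P$ be the set of roots of the nilradical of $P$, and let $\lambda$ be their sum. Let $V$ be the irreducible module of highest weight $\lambda$, with a $K$-invariant norm, and put $N=\dim V$. Then $X$ is the closed orbit in $\mathbf P(V)$, and the opposite flag manifold $Y$ is the closed orbit in $\mathbf P(V^*)$. Choose unit vectors $v_x,u_y$ over $x\in X$, $y\in Y$, and define
$$D(x,y)=|u_y(v_x)|^2\in[0,1].$$

Integrals are taken against the $K$-invariant probability measures $dx,dy$ unless indicated otherwise. Both embeddings are anticanonical. Thus, in holomorphic coordinates, $dx$ has density $|v(z)|^{-2}$ for a holomorphic lift $v(z)$, and similarly for $dy$. The Jacobians of $g\in G$ are $J_g(x)=|gv_x|^{-2}$ and $J_g(y)=|gu_y|^{-2}$, and
$$D(gx,gy)=J_g(x)J_g(y)D(x,y).$$
So $D^{-1}dx\,dy$ is $G$-invariant, and $D^{-\theta}$ is the Knapp–Stein intertwining kernel on densities. On $\mathbf{CP}^1=S^2$, $D$ is a multiple of $|x-y|^4$.

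A *density* will mean a probability density, and $\operatorname{Ent}f=\int f\log f$. The group acts on pairs of densities by applying $f\mapsto(f\circ g)J_g$ to both members. The *standard pairs* are $(J_g,J_g)$, the orbit of $(1,1)$.

Put $b_\alpha=\langle\lambda,\alpha\rangle/\langle\rho,\alpha\rangle$, where $\rho$ is half the sum of the positive roots. Then
$$c(\theta):=\iint D^{-\theta}=\prod_{\alpha\in\Delta_P}\frac1{1-\theta b_\alpha},\qquad \theta<\theta_c:=\frac1{\max b_\alpha}.\tag{1}$$
Indeed, for an integer $m\ge0$, Schur orthogonality gives $\iint D^m=1/\dim V_{m\lambda}$. By Weyl's formula these are the moments of $\prod t_\alpha^{b_\alpha}$, with $t_\alpha$ independent and uniform on $[0,1]$. Hence $D$ has that distribution. In particular $\iint\log D=-\sum b_\alpha$.

### 1.3. Results

**Theorem 1 (logarithmic HLS).** For all densities $f$ on $X$ and $h$ on $Y$ of finite entropy,
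$$\iint f(x)h(y)\log\frac1{D(x,y)}\le \operatorname{Ent}f+\operatorname{Ent}h+\sum_{\alpha\in\Delta_P}b_\alpha .$$
Equality holds exactly for the standard pairs.

**Theorem 2 (HLS).** Put $p=1/(1-\theta)$, and let $\varphi\in L^p(X)$ and $\psi\in L^p(Y)$ be nonnegative and nonzero.

(a) For every $\theta<0$,
$$\iint D^{-\theta}\varphi\psi\ge c(\theta)\|\varphi\|_p\|\psi\|_p.$$

(b) There is $\theta_0=\theta_0(X)>0$ such that, for $0<\theta<\theta_0$,
$$\iint D^{-\theta}\varphi\psi\le c(\theta)\|\varphi\|_p\|\psi\|_p.$$

In (a) and (b), equality holds exactly when $\varphi^p,\psi^p$ are constant multiples of the members of a standard pair.

(c) If $X$ is a projective space, the inequality in (b) holds for all $0<\theta<\theta_c$.

**Theorem 3 (Liouville theorem).** Suppose densities $f,h$ satisfy a.e., with positive constants $C_1,C_2$, either
$$f=C_1\exp\Big(-\int h\log D\,dy\Big),\qquad h=C_2\exp\Big(-\int f\log D\,dx\Big),$$
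or, for some $\theta<0$,
$$f^\theta=C_1\int D^{-\theta}h^{1-\theta}dy,\qquad h^\theta=C_2\int D^{-\theta}f^{1-\theta}dx.$$
Then $(f,h)$ is a standard pair.

The first two inequalities come from a general multilinear principle.

**Theorem 4 (symmetry principle).** Let a compact connected Lie group $K$ act holomorphically and transitively on each of the flag manifolds $X_1,\dots,X_r$. Let $s\ne0$ be a holomorphic section of the $k$-th power of the anticanonical bundle of $M=\prod X_i$, where $k\ge1$. Assume that its norm $|s|$, induced by the invariant volume, is invariant under the diagonal action of $K$. Put $D=|s|^{2/k}$. Then for every convex nondecreasing $F:\mathbb R\to[0,\infty)$ and all densities $f_i$,
$$\int_M F\big(\log(Df_1\cdots f_r)\big)f_1\cdots f_r\ \ge\ \int_M F(\log D).$$

**Limits of the results.** The constant $\theta_0$ comes from a compactness argument and is not explicit. I do not prove (b) up to $\theta_c$ for general $X$. Nor do I treat general real forms, such as the remaining quaternionic and octonionic cases.

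### 1.4. Examples and comments

*Matrices.* Take $X=\mathrm{Gr}(n,\mathbb C^{2n})$, put $p=4n/(4n-\sigma)$, and let $\Omega_n=\int_{M_n(\mathbb C)}\det(I+xx^*)^{-2n}$. With Lebesgue measure on $M_n(\mathbb C)$, Theorem 2 gives, for small $\sigma>0$,
$$\iint\frac{\varphi(x)\psi(y)}{|\det(x-y)|^{\sigma}}\le \Omega_n^{\sigma/2n}\prod_{i,j=1}^n\Big(1-\frac{\sigma}{2(i+j-1)}\Big)^{-1}\|\varphi\|_p\|\psi\|_p.$$
The reverse inequality holds for all $\sigma<0$. The pair $\varphi=\psi=\det(I+xx^*)^{-2n/p}$ is extremal. For $n=1$ this is Lieb's constant on $\mathbb R^2$.

*Beckner's inequality in even dimensions.* Let $X$ be one family of maximal isotropic subspaces $E\subset\mathbb R^{2m+1,1}\otimes\mathbb C$. The twistor map $E\mapsto E\cap\bar E$ fibres $X$, and likewise $Y$, over $S^{2m}$. The group $SO_0(2m+1,1)$ maps fibres isometrically, so its Jacobians are those on $S^{2m}$. By two-transitivity, the average of $\log D$ over the fibres above $\xi,\eta$ is $4m\log|\xi-\eta|$ plus a constant. Thus Theorem 1, for densities constant on fibres, is the Beckner–Carlen–Loss inequality on $S^{2m}$.

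*The exponential form.* Let $L$ have kernel $-\log D-\sum b_\alpha$. By the Gibbs variational principle, Theorem 1 is equivalent to
$$\log\int_Xe^{Lh}\le\operatorname{Ent}h.$$
On spheres $L\ge0$, and Legendre duality then gives the quadratic Beckner–Onofri inequality. This positivity fails in higher rank. If $G$ is simple of rank at least two and $X=Y$, it would make $g\mapsto J_g-1$ a Hilbert space cocycle of unbounded squared norm $2\operatorname{Ent}J_g$, contrary to Kazhdan's property (T). The arguments of [BFM, FL] use positivity, so a different method is needed.

*Method.* We show that every critical point of a regularized problem is nondegenerate in the directions of its symmetries, and is therefore $K$-invariant. The identity behind this was suggested by convexity along Kähler geodesics [Bn] and by the complex interpolation proof of Santaló's inequality [CE]. The dimension count in Section 4 follows Matsushima [M]. Subcritical regularization was used on the CR sphere in [HY].

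## 2. A Bochner identity

Let $M$ be a compact connected Kähler manifold. Let $\mu$ be a smooth positive probability measure on $M$, with density $m$ in holomorphic coordinates. For a smooth $(1,0)$ vector field $U=U^j\partial_j$, put
$$\operatorname{div}U=m^{-1}\partial_j(mU^j),\qquad \operatorname{Ric}_\mu(U)=-(\log m)_{j\bar k}U^j\overline{U^k},\qquad \tau(U)=\partial_{\bar k}U^j\,\overline{\partial_{\bar j}U^k}.$$
These expressions do not depend on the coordinates, and the last two are real. Also $\int U\phi\,d\mu=-\int\phi\operatorname{div}U\,d\mu$.

**Lemma 5.** For each smooth real $a$ with $\int a\,d\mu=0$, there is $U$ with $\operatorname{div}U=a$ and $\tau(U)=|\bar\partial U|^2$. If $a=0$, we take $U=0$.

*Proof.* Fix a Kähler metric $g$ and take $U=g^{j\bar k}\phi_{\bar k}\partial_j$, with $\phi$ complex valued. The operator $\phi\mapsto-\operatorname{div}U$ is elliptic and self-adjoint in $L^2(\mu)$, with quadratic form $\int|\bar\partial\phi|^2d\mu$. Its kernel consists of the constants, so $\operatorname{div}U=a$ is solvable. At the centre of normal coordinates, $\partial_{\bar k}U^j=\phi_{\bar j\bar k}$ is symmetric in $j,k$. Hence $\tau=|\bar\partial U|^2$. ∎

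Suppose $a=\operatorname{div}U$ is real, and put $T=(\bar UU^j)\partial_j$. Direct differentiation gives
$$\operatorname{div}T=\tau+\operatorname{Ric}_\mu+\bar Ua.\tag{2}$$
Set $e=\tau+\operatorname{Ric}_\mu+Ua+\bar Ua$. Integrating (2) gives
$$\int(\tau+\operatorname{Ric}_\mu)\,d\mu=\int a^2d\mu,\qquad \int e\,d\mu=-\int a^2d\mu.\tag{3}$$

**Lemma 6.** Let $w:M\to\mathbb R$ and $F:\mathbb R\to\mathbb R$ be smooth. Put $\Gamma=F+F'$ and $R(U)=w_{j\bar k}U^j\overline{U^k}+\operatorname{Ric}_\mu(U)$. Then, with $F$, $\Gamma$ and their derivatives evaluated at $w$,
$$\int\Big[F''|Uw-a|^2+F'(R+\tau)\Big]d\mu=\int\Big[(\Gamma+\Gamma')a^2+\Gamma e\Big]d\mu.\tag{4}$$

*Proof.* For $\phi=F(w)$ we have
$$U\bar U\phi=F''|Uw|^2+F'(R-\operatorname{Ric}_\mu)+\bar T\phi.$$
Integration by parts and (2) give
$$\int U\bar U\phi\,d\mu=\int(a^2+\bar Ua)\phi\,d\mu,\qquad \int\bar T\phi\,d\mu=-\int(\tau+\operatorname{Ric}_\mu+Ua)\phi\,d\mu.$$
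Hence
$$\int\big[F''|Uw|^2+F'(R-\operatorname{Ric}_\mu)\big]d\mu=\int F\,(a^2+e)\,d\mu.$$
Another integration by parts gives
$$-2\operatorname{Re}\int aF''\,Uw\,d\mu=\int F'(2a^2+Ua+\bar Ua)\,d\mu.$$
Add these two identities, and add $\int[F''a^2+F'(\operatorname{Ric}_\mu+\tau)]d\mu$ to both sides. ∎

Now let $M=\prod X_i$ and $\mu=\bigotimes\mu_i$, where $\mu_i=f_i\,dx_i$ is smooth and positive. Given a function $\Theta$ on $M$, put $w=\Theta+\sum\log f_i$. The Euler–Lagrange equations of $\int F(w)\,d\mu$ are
$$\int\Gamma(w)\prod_{j\ne i}d\mu_j\equiv\kappa\quad\text{on }X_i,\qquad i=1,\dots,r.\tag{5}$$
The constant is necessarily the same for every $i$.

**Lemma 7.** Assume (5). Let $Z_i$ be real vector fields on $X_i$ whose joint flow $g_t$ preserves $e^{-\Theta}\prod dx_i$. Let $a_i$ be the $\mu_i$-divergence of $Z_i$, and choose $U_i$ on $X_i$ by Lemma 5. Then the right side of (4) vanishes for $U=\sum U_i$ and $a=\sum a_i$.

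This holds for smooth $\Theta$. It also holds for $\Theta=\log D$ when $F(w)=w$ or $F(w)=e^{-\theta w}$ with $\theta<0$.

*Proof.* Let $j_t=d(g_t^*\mu)/d\mu$. This function is smooth, its $t$-derivative at $0$ is $a$, and $w\circ g_t=w+\log j_t$. By change of variables,
$$\int\Gamma(w+\log j_t)\,(a_i\circ g_t)\,j_t\,d\mu$$
is independent of $t$. In all the stated cases we may differentiate under the integral. Using (5), we get
$$\int(\Gamma+\Gamma')aa_i\,d\mu=-\int\Gamma\,Z_ia_i\,d\mu=\kappa\int a_i^2d\mu_i.$$
On the other hand, $e=\sum e(U_i)$ is a sum of functions of one variable. So (5) and (3) give $\int\Gamma e\,d\mu=-\kappa\sum\int a_i^2d\mu_i$. The two contributions cancel. ∎

## 3. Proof of Theorem 4

Fix $c\in\mathbb R$ and $\varepsilon,\delta>0$. We first use
$$F(w)=\delta\log\big(1+e^{(w-c)/\delta}\big)+\delta w,\qquad \Theta=\tfrac1k\log(|s|^2+\varepsilon).$$
Here $F'\ge\delta$, $F''\ge0$, and all derivatives of $F$ of positive order are bounded.

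If $m_0$ is the local density of $\prod dx_i$, then $|s|^2=|s_0|^2m_0^k$ with $s_0$ holomorphic. The form $R$ in Lemma 6 is therefore the Levi form of
$$\Theta-\log m_0=\tfrac1k\log\big(|s_0|^2+\varepsilon m_0^{-k}\big).$$
The function $-\log m_0$ is strictly plurisubharmonic, being a potential for the product of the anticanonical Fubini–Study forms. Hence $R$ is positive definite.

Consider $I=\int F(\Theta+\sum\log f_i)\prod f_i$ on tuples of densities.

*A minimizer exists.* We have $I\ge\delta\sum\operatorname{Ent}f_i-C$. Along a subsequence of a minimizing sequence, each $f_i$ therefore converges weakly in $L^1$. Their product is uniformly integrable, and testing on product sets shows that it converges weakly to the product of the limits. The integrand $t\mapsto tF(\Theta+\log t)$ is convex and bounded below, so the limit is a minimizer.

*It is smooth and positive.* Fix $f_2,\dots,f_r$. Then $I=\int\Psi(x_1,f_1(x_1))\,dx_1$, where
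$$\partial_t\Psi(x_1,e^\sigma)=\int\Gamma\Big(\Theta+\sigma+\sum_{j>1}\log f_j\Big)\prod_{j>1}f_j\,dx_j.$$
This function is smooth in $(x_1,\sigma)$, and its $\sigma$-derivative lies between two positive constants. For each $\kappa$, the equation $\partial_t\Psi(x_1,e^\sigma)=\kappa$ thus has a unique solution $\sigma(x_1)$, which is smooth. For one value of $\kappa$ we have $\int e^\sigma=1$. Strict convexity forces $f_1=e^\sigma$. The same argument applies to each $f_i$, and (5) holds.

*It is constant.* Apply Lemma 7 to the fields $Z_i$ generated by an element of $\mathfrak k$. The right side of (4) vanishes, and every term on the left is nonnegative. Since $F'>0$ and $R$ is positive definite, $U=0$. Hence $a_i=Z_i\log f_i=0$. By transitivity, $f_i\equiv1$.

Thus $I\ge I(1,\dots,1)$. For bounded densities, let $\varepsilon\to0$ and then $\delta\to0$. Since $\log D\in L^1$, dominated convergence proves the theorem for $F(w)=(w-c)_+$.

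For general densities, let $m_n=\prod\int\min(f_i,n)$, so that $m_n\to1$. Apply the bounded case to the normalized truncations, with $c-\log m_n$ in place of $c$. This gives
$$m_n\int(\log D-c+\log m_n)_+\le\int\Big(\log\big(D\prod f_i\big)-c\Big)_+\prod f_i.$$
Now let $n\to\infty$. Finally, every $F$ in the theorem equals $F(-\infty)+\int(w-c)_+F''(dc)$ with $F''\ge0$. ∎

From now on $M=X\times Y$ and $w=\log(Dfh)$. The pairing $u(v)$ is an anticanonical section, so Theorem 4 applies. Taking $F(w)=e^{-\theta w}$ gives the inequality in Theorem 2(a), with $f,h$ proportional to $\varphi^p,\psi^p$. Taking $\max(w,c)=(w-c)_++c$ and letting $c\to-\infty$ gives the inequality in Theorem 1.

## 4. Proof of Theorem 3 and the equality cases

**Step 1: solutions are smooth and positive.** Suppose first that $\theta<0$. The integral $\int D^{-\theta}h^{1-\theta}dy$ is finite on a set of positive measure. Choose $x_1,\dots,x_N$ in that set with the $v_{x_j}$ spanning $V$. Then $\sum_jD(x_j,y)^{-\theta}$ has a positive lower bound, so $h^{1-\theta}\in L^1$. The equation now shows that $f$ is continuous and positive. The same holds for $h$.

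In the logarithmic case, write $h=h_1+h_2$, with $h_1$ bounded, $h_2\ge0$ and $0<\delta=\int h_2<\theta_c/2$. Jensen's inequality gives
$$\exp\Big(-2\int h_2\log D\,dy\Big)\le\delta^{-1}\int D^{-2\delta}h_2\,dy.$$
By (1), $f\in L^2$. The $L^2$ norm of $\log D(\cdot,y)$ is finite and independent of $y$, so $\log h$ is bounded. Likewise $\log f$ is bounded.

Both $\log D$ and its exponentials $D^{-\theta}$, $\theta<0$, belong to $W^{1,1}$. Lifted to $K$, the integral operators are therefore convolutions with $W^{1,1}$ functions. They map $L^\infty$ to $C^1$ and $C^j$ to $C^{j+1}$. Hence $f,h$ are smooth.

**Step 2: holomorphic vector fields.** Let $Z\in\mathfrak g$ act by real vector fields on $X$ and $Y$. Its flow preserves $D^{-1}dx\,dy$. The equations of Theorem 3 are exactly (5) for $F(w)=w$ or $F(w)=e^{-\theta w}$. Construct $a_i,U_i$ as in Lemma 7.

Apply (4) to $w_\varepsilon=\log((D+\varepsilon)fh)$, for which $R\ge0$. This gives
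$$\int F'(w_\varepsilon)\big(|\bar\partial U_1|^2+|\bar\partial U_2|^2\big)d\mu\le\int\big[(\Gamma+\Gamma')(w_\varepsilon)a^2+\Gamma(w_\varepsilon)e\big]d\mu.$$
By dominated convergence and Lemma 7, the right side tends to zero with $\varepsilon$. Since $F'(w)>0$ a.e., $U_1$ is holomorphic.

**Step 3: the stabilizer.** By Step 2, the real-linear map $Z\mapsto a_1$ takes values in the space of $\mu_1$-divergences of holomorphic vector fields on $X$. That space has complex dimension at most $\dim_{\mathbb C}\mathfrak g=\dim K$. Real functions that are independent over $\mathbb R$ are independent over $\mathbb C$, so the map has rank at most $\dim K$. As $\dim_{\mathbb R}\mathfrak g=2\dim K$, its kernel has dimension at least $\dim K$.

This kernel is the Lie algebra of the stabilizer of $f\,dx$. On the stabilizer, $|gv_x|^2=f(gx)/f(x)$ is uniformly bounded. The $v_x$ span $V$ and $G\to SL(V)$ is proper, so the stabilizer is compact. By its dimension it equals some $g^{-1}Kg$. Hence $f=J_g$. The second equation determines $h$ from $f$, so $h=J_g$. ∎

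**Equality.** Suppose equality holds in Theorem 1 or Theorem 2(a). Each density is then optimal with the other fixed. The equality cases of Jensen's and Hölder's inequalities give the equations of Theorem 3, so the pair is standard. Standard pairs give equality by invariance. This completes the proofs of Theorems 1 and 2(a).

## 5. Proof of Theorem 2(b)

We show that hypothetical counterexamples converge, modulo $G$, to $(1,1)$ as $\theta\to0$. We then exclude them by a spectral gap. This is the scheme of Bianchi–Egnell [BE], with a splitting by height as in [DEFFL].

### 5.1. Three preliminary lemmas

Let $\mathcal E=\{x\mapsto\langle Zv_x,v_x\rangle:Z\in\mathfrak p\}$. By the formula for $J_g$, this is the space of $dx$-divergences of the real fields in $\mathfrak g$. In particular, a real function that is the $dx$-divergence of a holomorphic field lies in $\mathcal E$.

Put $k_\theta=(D^{-\theta}-1)/\theta\ge0$ and $k_0=-\log D$. We write $k_\theta(a,b)=\iint k_\theta\,a(x)b(y)$.

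**Lemma 8.** There is $\Lambda<1$ such that $|k_0(a,b)|\le\Lambda\|a\|_2\|b\|_2$ whenever $a\perp\mathbb R\oplus\mathcal E$.

*Proof.* Let $a,b$ be smooth of mean zero, and let $U_1,U_2$ be given by Lemma 5. Use (4) with $F(w)=w$, $\mu=dx\,dy$ and $w=\log(D+\varepsilon)$. The integral of $w$ in either variable is constant. Using (3) and letting $\varepsilon\to0$, we obtain
$$\|a\|_2^2+\|b\|_2^2-2k_0(a,b)\ge\int|\bar\partial U_1|^2.$$
The operator with kernel $k_0$ is compact and $K$-equivariant. Its norm $\Lambda$ on $(\mathbb R\oplus\mathcal E)^\perp$ is therefore attained at $K$-finite, hence smooth, unit vectors $a,b$ of mean zero. If $\Lambda\ge1$, then $U_1$ is holomorphic. This gives $a\in\mathcal E$, a contradiction. ∎

For a positive Hermitian operator $H$ on $V$, write $|v|_H^2=\langle Hv,v\rangle$, and let $|u|_H$ be the dual norm. Define
$$\beta(H)=-\log\int|v_x|_H^{-2}dx-\log\int|u_y|_H^{-2}dy.$$
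Then $\beta(t\,g^*Hg)=\beta(H)$ for $t>0$ and $g\in G$.

**Lemma 9.** We have $\beta\ge0$. For each $C$, every $H$ with $\beta(H)\le C$ equals $t\,g^*H'g$, with $H'$ in a fixed compact set of positive operators.

*Proof.* Let $A$ be Hermitian. We first show that $\beta(e^{tA})$ is convex in $t$, which is a special case of [Bn].

Put $\phi_t=\log\langle e^{tA}v_x,v_x\rangle$. Let $\mu$ be the probability measure proportional to $e^{-\phi_t}dx$, and let $a=\dot\phi-\int\dot\phi\,d\mu$. The second derivative of $-\log\int e^{-\phi_t}$ is $\int(\ddot\phi-a^2)d\mu$. Choose $U$ by Lemma 5.

The function $\log|e^{\zeta A/2}v(z)|^2$ is plurisubharmonic in $(\zeta,z)$. So $\ddot\phi\ge0$ and $|U\dot\phi|^2\le\ddot\phi\operatorname{Ric}_\mu(U)$. By (3),
$$\Big(\int a^2d\mu\Big)^2=\Big|\int U\dot\phi\,d\mu\Big|^2\le\int\ddot\phi\,d\mu\cdot\int\big(a^2-|\bar\partial U|^2\big)d\mu.$$
Thus the second derivative is nonnegative. The same argument applies on $Y$.

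If the second derivative vanishes at $t=0$, then $U$ is holomorphic and $a\in\mathcal E$. So $\langle Av_x,v_x\rangle=\langle A'v_x,v_x\rangle$ for some $A'\in\mathfrak p\oplus\mathbb RI$. The function $\langle(A-A')v(z),v(z')\rangle$ is holomorphic in $z$, antiholomorphic in $z'$, and zero on the diagonal. It therefore vanishes identically, and $A=A'$.

We have $\beta(I)=0$, and $d\beta(I)=0$ by Schur's lemma. It follows that $\beta\ge0$, and that $\beta(e^A)>0$ for nonzero $A\perp\mathfrak p\oplus\mathbb RI$. By compactness and convexity, $\beta(e^A)\ge c|A|$ for such $A$ with $|A|\ge1$.

Finally, $\{t\,g^*g\}$ is a closed totally geodesic submanifold of the nonpositively curved space of positive operators. Nearest point projection writes every $H$ as $t\,g^*e^Ag$ with $A\perp\mathfrak p\oplus\mathbb RI$. ∎

The next lemma is an elementary relative of the density theorems for semialgebraic relations [FPS]. Write $\mathbb P=fh\,dx\,dy$.

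**Lemma 10.** Let $f,h$ be densities, let $t>0$, and suppose $\delta=\mathbb P\{Dfh\le t\}>0$. There is $H$ such that the sets $A=\{f|v_x|_H^2\le N\}$ and $B=\{h|u_y|_H^2\le Nt\}$ satisfy
$$\frac{\delta^{N+1}}{N+1}\le\int_Af\int_Bh\le N^2t\,e^{-\beta(H)}.$$

*Proof.* Let $\xi_0,\dots,\xi_N$ be copies of $\sqrt{f(x)}\,v_x$, where $x$ has density $f$. Let $\eta=\sqrt{h(y)}\,u_y$, where $y$ has density $h$. Take all of them independent. By Jensen's inequality, the event that $|\eta(\xi_j)|^2\le t$ for all $j$ has probability at least $\delta^{N+1}$.

Almost surely any $N$ of the $\xi_j$ form a basis. Taking the largest coefficient in a linear relation shows that one of the $\xi_j$ is a combination of the others with coefficients of modulus at most one. By symmetry, with probability at least $\delta^{N+1}/(N+1)$, the event occurs and $\xi_0$ has this property.

Fix $\xi_1,\dots,\xi_N$ so that the conditional probability is at least this large, and let $H$ make them orthonormal. On the event in question, $|\xi_0|_H^2\le N$ and $|\eta|_H^2\le Nt$. This proves the first inequality. The second follows from the definitions of $A$ and $B$. ∎

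Since $\beta\ge0$, we obtain $\mathbb P\{e^w\le t\}\le Ct^{1/(N+1)}$, uniformly in $f,h$. Put $\theta_1=1/(2N+2)\le1/6$. Integrating this tail bound and using Hölder's inequality gives
$$\iint D^{-\theta}\varphi\psi\le e^{C\theta}\|\varphi\|_p\|\psi\|_p\qquad(0<\theta\le\theta_1).\tag{6}$$

### 5.2. Compactness

Let $F_\theta(w)=(1-e^{-\theta w})/\theta$, which increases to $F_0(w)=w$ as $\theta\downarrow0$. Put $I_\theta(f,h)=\iint F_\theta(w)fh$.

Suppose that Theorem 2(b), including its equality statement, is false. Then there are $\theta_n\downarrow0$ and nonstandard pairs $(f_n,h_n)$ with
$$I_{\theta_n}(f_n,h_n)\le I_{\theta_n}(1,1).\tag{7}$$

**Claim.** After applying elements of $G$ and passing to a subsequence, $f_n\to1$ and $h_n\to1$ in $L^1$.

For fixed $0<\theta<\theta_1$ and large $n$, (7) implies $I_\theta(f_n,h_n)\le I_0(1,1)$. By (6), the negative part of $F_\theta(w_n)$ has expectation bounded independently of $\theta$ and $n$. So $\limsup_n\mathbb P_n\{w_n>m\}\le C/F_\theta(m)$ for $m>0$. Letting $\theta\to0$ gives
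$$\limsup_n\mathbb P_n\{w_n>m\}\le C/m.\tag{8}$$

*Uniform integrability.* By (8), Lemma 10 applies with a fixed $t$ and $\delta\ge1/2$. It gives $H_n$ with $\beta(H_n)$ bounded. By Lemma 9, after acting by $G$, there are sets $A_n,B_n$ and numbers $t_n>0$ such that
$$\int_{A_n}f_n\ge c,\qquad\int_{B_n}h_n\ge c,\qquad f_n\le C/t_n\ \text{on }A_n,\qquad h_n\le Ct_n\ \text{on }B_n.$$
These bounds force $t_n$ to stay between two positive constants.

The distribution of $D(x,\cdot)$ does not depend on $x$ and has no atom at zero. So for some $\eta>0$ and every $x$, the set $\{y\in B_n:D(x,y)h_n(y)\ge\eta\}$ has $h_n$-mass at least $c/2$. Consequently
$$\frac c2\int_{\{f_n>r\}}f_n\le\mathbb P_n\{w_n>\log(\eta r)\}.$$
By (8), the $f_n$ are uniformly integrable, and likewise the $h_n$. Pass to weak $L^1$ limits $f,h$, which are densities.

*The limit.* Fix $\theta<\theta_1$. Let $\varphi,\psi$ be weak limits of $f_n^{1-\theta},h_n^{1-\theta}$ along any common subsequence. By concavity, $\varphi\le f^{1-\theta}$ and $\psi\le h^{1-\theta}$.

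By Hölder's inequality and (6), the set $\{D<\varepsilon\}$ contributes at most $C\,\mathbb P_n\{D<\varepsilon\}^{1-\theta/\theta_1}$ to $\iint D^{-\theta}(f_nh_n)^{1-\theta}$. This tends to zero with $\varepsilon$, uniformly in $n$. We can therefore pass to the limit:
$$I_\theta(f,h)+\frac1\theta\iint D^{-\theta}\big((fh)^{1-\theta}-\varphi\psi\big)\le I_0(1,1).\tag{9}$$
Monotone convergence gives $I_0(f,h)\le I_0(1,1)$. In particular $w_+$ is $\mathbb P$-integrable.

For small $\eta$ and every $x$, the set $\{D(x,\cdot)h\ge\eta\}$ has $h$-mass at least $1/2$. Hence $\int f\log_+(\eta f)<\infty$, and similarly for $h$. Theorem 1 now shows that $(f,h)$ is standard. After applying one more fixed element of $G$, we may assume $f=h=1$.

*Strong convergence.* Since $D^{-\theta}\ge1$ and $\psi\le1$, (9) gives
$$\theta^{-1}\Big(1-\int\varphi\Big)\le I_0(1,1)-I_\theta(1,1).$$
The inequality $t^{1-\theta}\le(1-2\theta)t+2\theta\sqrt t$ implies $\theta\int(\sqrt{f_n}-1)^2\le1-\int f_n^{1-\theta}$. Therefore
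$$\limsup_n\int(\sqrt{f_n}-1)^2\le I_0(1,1)-I_\theta(1,1).$$
Let $\theta\to0$, and argue in the same way for $h_n$. This proves the claim.

We may also arrange that
$$\int(f_n-1)\xi=0\qquad\text{for all }\xi\in\mathbb R\oplus\mathcal E.\tag{10}$$
Indeed, consider the maps $\mathfrak p\to\mathcal E^*$ that send $Z$ to the functional $\xi\mapsto\int\xi(e^{-Z}x)f_n\,dx$. Near $0$ they converge in $C^1$ to a map that vanishes at $0$ and has surjective derivative there. So they have zeros $Z_n\to0$. We act on the pair by $e^{Z_n}$.

### 5.3. The local argument

We suppress $n$, and $o(\cdot)$ refers to $n\to\infty$. Put $a=f^{1-\theta}-1$ and $b=h^{1-\theta}-1$. Since $|a|^p\le|f-1|$, we have $\|a\|_p\to0$, and likewise $\|b\|_p\to0$. Define
$$\omega(t)=\frac{(1+t)^p-1-pt}{p-1},\qquad \sigma^2=\int\omega(a)+\int\omega(b).$$
Here $\sigma>0$, because the pair is not standard. The normalization of $f$ gives $\int a=-\theta\int\omega(a)$, and similarly for $b$. In particular $\theta\sigma^2\to0$.

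We have the expansion
$$\iint D^{-\theta}(1+a)(1+b)=c(\theta)(1-\theta\sigma^2)+\int a\int b+\theta k_\theta(a,b).$$
By (7), the left side is at least $c(\theta)$, and $c(\theta)\ge1$. Hence
$$k_\theta(a,b)\ge(1-o(1))\sigma^2.\tag{11}$$

Fix $\delta\in(0,1)$ with $\Lambda(1+\delta)<1$. We use $\omega''=p(1+t)^{p-2}$, convexity, and the bound $(1+t)^p\ge1+t^p$ for $t\ge0$. These give, uniformly in $\theta$ and for $t\ge-1$,
$$\omega(t)\ge\frac{t^2}{2(1+\delta)}\quad(|t|\le\delta),\qquad |t|\le C\omega(t),\quad |t|^p-|t|\le C\theta\,\omega(t)\quad(|t|>\delta).\tag{12}$$
Split $a=a'+a''$ with $a'=a\mathbf 1_{|a|\le\delta}$, and split $b$ in the same way. Put $\alpha=\|a''\|_p$ and $\gamma=\|b''\|_p$. Then $\alpha$, $\gamma$, $\|a'\|_2$ and $\|b'\|_2$ tend to zero, and
$$\|a'\|_2^2+\|b'\|_2^2\le2(1+\delta)\sigma^2,\qquad \|a''\|_1+\|b''\|_1+\alpha^p+\gamma^p\le C\sigma^2.$$

*The two large parts.* By (12),
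$$\alpha-\|a''\|_1=(\alpha-\alpha^p)+\int(|a''|^p-|a''|)\le C\theta\big(\alpha\log(1/\alpha)+\sigma^2\big),$$
and similarly for $\gamma$. By (6),
$$\theta k_\theta(|a''|,|b''|)\le e^{C\theta}\alpha\gamma-\|a''\|_1\|b''\|_1.$$
Combining these estimates gives
$$|k_\theta(a'',b'')|\le C\alpha\gamma\Big(1+\log\frac1{\alpha\gamma}\Big)+C(\alpha+\gamma)\sigma^2=o(\sigma^2).$$
The last step uses $(\alpha\gamma)^{p/2}\le C\sigma^2$ and $p/2\le3/5$.

*The mixed parts.* The norms $\|k_\theta(\cdot,y)\|_2$ are uniformly bounded. So $|k_\theta(a',b'')|\le C\|a'\|_2\|b''\|_1=o(\sigma^2)$. The same holds for $k_\theta(a'',b')$.

*The two small parts.* We have $f-1=pa+(p-1)\omega(a)$. So (10) gives $|\int a\xi|\le C\theta\sigma^2=o(\sigma)$ for each fixed $\xi\in\mathbb R\oplus\mathcal E$. Also $\|a''\|_1^2\le C\alpha\sigma^2=o(\sigma^2)$. Thus the projection of $a'$ to $\mathbb R\oplus\mathcal E$ has norm $o(\sigma)$. Since $k_\theta\to k_0$ in $L^2$, Lemma 8 gives
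$$|k_\theta(a',b')|\le\big(\Lambda(1+\delta)+o(1)\big)\sigma^2.$$

Together these estimates contradict (11). This proves Theorem 2(b). ∎

## 6. Proof of Theorem 2(c)

Let $X=\mathbf P(\mathbb C^\ell)$. Then $D=|y(x)|^{2\ell}$ for unit vectors $x\in\mathbb C^\ell$ and $y\in(\mathbb C^\ell)^*$, and $\theta_c=1/\ell$. Write $\theta=s/\ell$ with $0<s<1$. By duality and approximation, it suffices to prove
$$\Big\|\int D^{-\theta}h^{1-\theta}dy\Big\|_{1/\theta}\le c(\theta)\tag{13}$$
for smooth positive densities $h$.

Let $dm$ be Lebesgue measure divided by $\pi^\ell$. If $q>0$ away from the origin and $q(\zeta y)=|\zeta|^2q(y)$, polar coordinates give
$$\int e^{-q}dm=\int_Yq^{-\ell},\qquad\int qe^{-q}dm=\ell\int e^{-q}dm.\tag{14}$$
Take $q(y)=|y|^2h([y])^{-1/\ell}$. For $x\in\mathbb C^\ell$, define
$$S(x)=\int e^{-q(y)-|y(x)|^2}dm(y),\qquad \Phi(x)=\int\Big(\int_0^{|y(x)|^2}\frac{1-e^{-r}}r\,dr\Big)e^{-q(y)}dm(y).$$
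Differentiation gives
$$\sum_jx_j\Phi_j=1-S,\qquad \Phi_{j\bar k}=\int y_j\bar y_k\,e^{-q(y)-|y(x)|^2}dm(y).$$

By (14), the probability density $e^{-q-|y(x)|^2}/S(x)$ has Shannon entropy $\ell+\log S(x)$ relative to $dm$. Its second moment matrix is $(\Phi_{j\bar k}/S)$. The complex Gaussian with these second moments has maximal entropy, equal to $\ell+\log\det(\Phi_{j\bar k}/S)$. Hence
$$\det\Phi_{j\bar k}\ge S^{\ell+1}.\tag{15}$$

Along each ray, $S$ decreases from $1$ to $0$ with negative derivative. So for $0<t<1$, the set $B_t=\{1-S\le t\}$ is a smooth, circle-invariant, star-shaped domain. Let $r_t$ be its radial function. On $\partial B_t$ we have $\sum x_j\Phi_j=t$. Thus $d^c\Phi$, suitably normalized, is $t$ times a connection form for the Hopf fibration $\partial B_t\to X$. By Stokes' theorem and Chern–Weil theory, the Monge–Ampère mass of $B_t$ is the same as for the potential $|x|^2$:
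$$\int_{B_t}\det\Phi_{j\bar k}\,dm=\frac{t^\ell}{\ell!}.$$
With (15), this yields
$$\int_Xr_t^{2\ell}=\ell!\,m(B_t)\le\int_0^t(1-r)^{-\ell-1}d(r^\ell)=\Big(\frac t{1-t}\Big)^\ell.$$

By (14), $S(x)=\int_Y(h^{-1/\ell}+|y(x)|^2)^{-\ell}$. So for unit $x$,
$$\int_0^1r_t(x)^{2s}dt=\int_0^\infty S(rx)\,d(r^{2s})=C_{s,\ell}\int D^{-\theta}h^{1-\theta}dy.$$
By Minkowski's inequality, the $L^{\ell/s}(X)$ norm of the left side is at most $\int_0^1(t/(1-t))^sdt<\infty$. For $h=1$ we have $S=(1+|x|^2)^{-1}$, and every step is an equality. This proves (13). ∎
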